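\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[reqno]{amsmath}
\usepackage{amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\setlist[enumerate]{label=(\roman*),leftmargin=2em}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\ind}{\mathbf 1}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\cU}{\mathcal U}
\newcommand{\cG}{\mathcal G}
\newcommand{\cY}{\mathcal Y}
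\newcommand{\GOE}{\mathrm{GOE}}
\newcommand{\Sine}{\mathrm{Sine}_1}
\newcommand{\scl}{\mathrm{sc}}
\DeclareMathOperator*{\Avg}{Avg}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diag}{diag}
\numberwithin{equation}{section}
\title{Random matrix statistics for point scatterers\\ on the cubic three-torus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study the Laplacian on the cubic three-torus with $k$ point scatterers at
generic positions and with arbitrary fixed couplings. At high energy the new
eigenvalues form clusters of $k$ levels. We show that a rescaled cluster is
asymptotically the spectrum of a mixture of $k\times k$ Wigner matrices,
although the positions supply only $3k$ parameters. If the energy and then
$k$ tend to infinity, the unfolded spacings converge to the GOE law and the
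eigenfunctions converge to Berry's random wave. The proof combines the
Aldous--Hoover theorem, a sieve estimate for sums of four lattice points on
a sphere, and universality for Wigner matrices with few moments.
\end{abstract}

\section{Introduction}

Two predictions describe a chaotic quantum system with time-reversal
symmetry. According to Bohigas, Giannoni and Schmit \cite{BGS}, its levels
are spaced like the eigenvalues of the Gaussian orthogonal ensemble (GOE).
According to Berry \cite{Berry}, its eigenfunctions look locally like a
Gaussian superposition of plane waves. \v{S}eba \cite{Seba} proposed point
scatterers as a solvable setting in which to look for this behavior. One
scatterer is not enough on the cubic three-torus: Lutsko \cite{Lutsko} proved
that the spacings have an arithmetic limit law, which gives mass of order
$s^5$ to $[0,s]$, while the GOE law gives mass of order $s^2$. We prove that
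both predictions emerge on the same torus as scatterers are added.

Let $\T^3:=\R^3/(2\pi\Z)^3$, with Haar measure of total mass one. Put
\[
 \cE_n:=\{v\in\Z^3:|v|^2=n\},\qquad r(n):=\#\cE_n,\qquad
 \cS:=\{n\geq0:r(n)>0\}.
\]
Thus $\cS$ is the spectrum of $-\Delta$. For $w\notin\cS$, the Green function
and its regularized value at the origin are
\begin{equation}\label{eq:green}
 g_w(x):=\sum_{v\in\Z^3}\frac{e^{iv\cdot x}}{|v|^2-w},\qquad
 G(w):=\sum_{n\geq0}r(n)\left(\frac1{n-w}-\frac n{n^2+1}\right).
\end{equation}
Place scatterers at distinct points $x_1,\ldots,x_k\in\T^3$, with extension
parameters $c=(c_1,\ldots,c_k)\in\R^k$; the operator is recalled in
Section~\ref{sec:spectral}. Neither the points nor the parameters depend on
the energy. The parameters are deterministic and may all be equal. We write
$\PP$ and $\E$ for probability and expectation over independent uniform
positions.

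The eigenvalues outside $\cS$ are called \emph{new}. For $0<m\in\cS$, let
$m_-$ be the preceding element of $\cS$. The interval $(m_-,m)$ contains at
most $k$ new eigenvalues
$\Lambda_{m,1}\leq\Lambda_{m,2}\leq\cdots$, which form the \emph{cluster} at
$m$. It also contains a unique zero $\lambda_m$ of $G$. Put
$D_m:=G'(\lambda_m)$. We shall see that a typical cluster has exactly $k$
members, spread around $\lambda_m$ on the scale $\sqrt{k/D_m}$, and that
for large $k$ their mean density is a semicircle. Accordingly, let $F_\scl$ be the
distribution function of $\rho_\scl(E):=(2\pi)^{-1}(4-E^2)_+^{1/2}$, and
define the unfolded levels and their spacing measure by
\[
 \xi_{m,j}:=kF_\scl\Bigl(\sqrt{D_m/k}\,(\Lambda_{m,j}-\lambda_m)\Bigr),
 \qquad
 \nu_m:=\frac1{k-1}\sum_{j<k}\delta_{\xi_{m,j+1}-\xi_{m,j}}.
\]
If the cluster has fewer than $k$ members, put $\nu_m:=\delta_0$.

Let $\mu_\GOE$ be the mean-one Gaudin--Mehta spacing law of the GOE
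\cite{Mehta}, let $d$ be the bounded Lipschitz distance between probability
measures, and let $\Avg_{m\leq X}$ be the average over $m\in\cS\cap(0,X]$.

\begin{theorem}\label{thm:goe}
For any choice of parameters $c=c^{(k)}\in\R^k$,
\begin{equation}\label{eq:goe}
 \lim_{k\to\infty}\ \limsup_{X\to\infty}\ \Avg_{m\leq X}\
 \E\,d(\nu_m,\mu_\GOE)=0.
\end{equation}
\end{theorem}

By convexity of $d$, the spacing measure $\Avg_{m\leq X}\nu_m$ of all the
clusters up to energy $X$ also converges to $\mu_\GOE$, in measure with
respect to the positions. The theorem says more, since the GOE law is already
visible in most individual clusters.

The second result concerns eigenfunctions. Berry's random wave is the
centered Gaussian field $B$ on $\R^3$ with covariance
\[
 \E B(y)B(y')=\frac{\sin|y-y'|}{|y-y'|}.
\]
Fix $y_1,\ldots,y_b\in\R^3$ and a bounded Lipschitz function
$\Phi:\R^b\to\R$. For real $\psi\in L^2(\T^3)$ put
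\begin{equation}\label{eq:Q}
 Q_m(\psi):=\int_{\T^3}\Phi\Bigl(\bigl(\psi(x+y_a/\sqrt m)\bigr)_{a\leq b}\Bigr)dx
 -\E\,\Phi\Bigl(\bigl(B(y_a)\bigr)_{a\leq b}\Bigr).
\end{equation}
Let $\Delta_{m,j}$ be the maximum of $|Q_m(\psi)|$ over the real
$L^2$-normalized eigenfunctions with eigenvalue $\Lambda_{m,j}$. If this
eigenvalue is missing, put $\Delta_{m,j}:=1$.

\begin{theorem}\label{thm:berry}
For any choice of parameters $c=c^{(k)}\in\R^k$,
\[
 \lim_{k\to\infty}\ \limsup_{X\to\infty}\ \Avg_{m\leq X}\
 \E\,\frac1k\sum_{j\leq k}\Delta_{m,j}=0.
\]
\end{theorem}

In particular, the value distribution of most new eigenfunctions is
asymptotically Gaussian.

Both theorems come from a description of the clusters at fixed $k$. Define
\begin{equation}\label{eq:W}
 Z_m:=-D_m^{-1/2}g_{\lambda_m},\qquad
 (W_m)_{ij}:=Z_m(x_i-x_j)\quad(i\neq j),\qquad (W_m)_{ii}:=0.
\end{equation}
Put $\gamma:=20/9$. Let $\cW_k(C)$ be the set of laws of real symmetric
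$k\times k$ matrices with zero diagonal whose entries above the diagonal are
independent, with mean zero, variance one, and $\gamma$th absolute moment at
most $C$. The entries need not be identically distributed. Write
$\theta_1(W)\leq\cdots\leq\theta_k(W)$ for the eigenvalues of $W$.

\begin{theorem}\label{thm:wigner}
For every $\varepsilon>0$ there are a set $\cR\subset\cS$ of lower relative
density at least $1-\varepsilon$ and a constant $C$ such that the following
hold for all fixed $k\geq2$ and $c\in\R^k$.
\begin{enumerate}
\item As $m\to\infty$ in $\cR$, we have $D_m\asymp\sqrt m$, the cluster at $m$
has $k$ members with probability tending to one, and
\[
 \max_{j\leq k}\bigl|\sqrt{D_m}\,(\Lambda_{m,j}-\lambda_m)-\theta_j(W_m)\bigr|
 \longrightarrow0\quad\text{in probability}.
\]
\item Every sequence $m\to\infty$ in $\cR$ has a subsequence along which the
law of $W_m$ converges to a mixture of laws in $\cW_k(C)$.
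\end{enumerate}
\end{theorem}

The spectrum therefore has two scales. The centers $\lambda_m$ follow the
arithmetic law of \cite{Lutsko}. Inside a cluster, on the scale $m^{-1/4}$,
the arithmetic survives in the width, and the statistics become universal as
$k$ grows.

The order of the limits in \eqref{eq:goe} lets the high-energy limit be taken
with a fixed number of scatterers. We obtain no rate in $k$, and the results hold in
measure over the positions, not for a specified configuration. We also do not
prove that the entries in Theorem~\ref{thm:wigner} become Gaussian, although
we expect this.

\subsection{Relation to earlier work}
For one scatterer on a three-dimensional torus, Rudnick--Uebersch\"ar
\cite{RU} computed the mean displacement of the new levels. On the cubic
torus, Kurlberg \cite{Kurlberg} proved level repulsion, and Lutsko
\cite{Lutsko} found the limiting spacing law and its small-gap asymptotic. We
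use the convergence results of \cite{Lutsko} to keep $\lambda_m$ away from
the poles of $G$.

If the unperturbed levels are assumed to be Poisson, one scatterer produces
the intermediate statistics computed by Bogomolny--Gerland--Schmit
\cite{BGerS}. That assumption is the Berry--Tabor conjecture, which we neither
use nor prove; see Kim--Marklof--Welsh \cite{KMW} for recent work on it in
dimension three. Billiards with several scatterers have been studied
numerically, for instance by Cheon--Shigehara \cite{CS}. Yesha \cite{Yesha}
proved equidistribution of eigenfunctions on a torus with two scatterers.
Kurlberg--Uebersch\"ar \cite{KU} showed that the eigenfunctions of a
Diophantine \v{S}eba billiard with one scatterer can have a non-Gaussian fourth moment.

In dimension two, Bourgain \cite{Bourgain} obtained Gaussian behavior for
suitable toral eigenfunctions from the scarcity of additive relations among
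lattice points on a circle. This method of moments fails for our sums over
spheres, whose normalized moments of order greater than six diverge. We use
only the bound for four-term relations due to Benatar--Maffucci \cite{BM},
together with a new estimate for four-term sums with nonzero total.

The random matrix input is Aggarwal's local law \cite{Aggarwal} and the
theorem of Landon--Sosoe--Yau on Dyson Brownian motion \cite{LSY}. Aggarwal
proves bulk universality under our moment condition, assuming that all
variances are comparable. Section~\ref{sec:rmt} adapts this to a zero
diagonal. The comparison used there follows Bourgade--Yau \cite{BY},
Huang--Landon--Yau \cite{HLY}, and \cite{Aggarwal}.

\subsection{Proof outline}
Expanding the spectral equation at $\lambda_m$ gives
$\det(tI-W_m+o(1))=0$, where $t=\sqrt{D_m}(w-\lambda_m)$. The function $Z_m$
is essentially a combination of the normalized sums
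\[
 Y_n(x):=r(n)^{-1/2}\sum_{v\in\cE_n}e^{iv\cdot x}
\]
with $n$ close to $m$. We do not know the limiting distribution of $Y_n$.
We also do not know that the entries of $W_m$ along a cycle become independent,
and their arguments add up to zero.

Neither fact is needed. The entries form an exchangeable array, and so does
each limit as $m\to\infty$. By the Aldous--Hoover theorem, the limiting
entries are independent once certain variables attached to the scatterers
are given. This statement alone is empty: at finite $m$ those variables are
the positions, and they determine the matrix. Its content comes from a
principle familiar for quasirandom graphs \cite{CGW}. If all nonzero Fourier
coefficients of $P$ are small, then $P(x_1-x_2)$ is almost uncorrelated with
every product $a(x_1)b(x_2)$. The conditional mean of such a function is
therefore constant in the limit.

We apply this to $Y_n$, $Y_nY_{n'}$ and $Y_n^4$. The first two show that the
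entries have conditional mean zero and conditional variance one. The third
bounds a higher conditional moment. It requires
\[
 \#\{(v_1,\ldots,v_4)\in\cE_n^4:v_1+\cdots+v_4=\xi\}=o(r(n)^2)
\]
uniformly for $\xi\neq0$. We prove this for almost all $n$ by a sieve. If
$-n$ is a nonresidue modulo $p$, a sum of two points of $\cE_n$ cannot be a
nonzero isotropic vector modulo $p$. Translating by $\xi$ moves this forbidden
set, so each such prime removes a proportion of order $1/p$ of the pairs.

Conditionally, we then have a Wigner matrix, and universality makes the laws
of its entries irrelevant. For the eigenfunctions we treat the observation
point as one more vertex of the array and apply the central limit theorem to
its row.

\subsection*{Notation}
We put $e(t):=e^{2\pi it}$ and
$\widehat P(\xi):=\int_{\T^3}P(x)e^{-i\xi\cdot x}dx$. The letter $p$ denotes an
odd prime and $\chi_p$ its Legendre symbol. We set $Y_n:=0$ for $n\notin\cS$.
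Subscripts on $\ll$ and $\asymp$ record the dependence of implied constants.
In Section~\ref{sec:rmt}, an event has \emph{overwhelming probability} if its
complement has probability $O_A(k^{-A})$ for every $A$.

\section{Preliminaries}

\subsection{The spectral equation}\label{sec:spectral}
For real $w\notin\cS$, the function $g_w$ is real, even, square integrable,
and smooth away from the origin. Define a symmetric matrix by
\[
 \Gamma(w)_{ii}:=G(w)-c_i,\qquad \Gamma(w)_{ij}:=g_w(x_i-x_j)\quad(i\neq j).
\]
The operator with point scatterers is the self-adjoint operator whose
resolvent has kernel
\[
 g_w(x-x')-\sum_{i,j}g_w(x-x_i)\bigl(\Gamma(w)^{-1}\bigr)_{ij}\,g_w(x_j-x');
\]
see \cite{AGHH} for this construction. A real number $w\notin\cS$ is an
eigenvalue exactly when $\Gamma(w)$ is singular, and its eigenspace is
\begin{equation}\label{eq:eigenspace}
 \Bigl\{\sum_iu_i\,g_w(\cdot-x_i):u\in\ker\Gamma(w)\Bigr\}.
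\end{equation}
By the resolvent identity, $\Gamma'(w)$ is the Gram matrix of the linearly
independent functions $g_w(\cdot-x_i)$. Hence each ordered eigenvalue of
$\Gamma(w)$ is strictly increasing on $(m_-,m)$. This proves that a cluster
has at most $k$ members, counted with multiplicity.

\subsection{Regular levels}
Given $M\geq1$, call $0<m\in\cS$ \emph{$M$-regular} if
\begin{equation}\label{eq:regular}
 \dist(\lambda_m,\cS)\geq\frac1M,\qquad r(m)\geq\frac{\sqrt m}M,\qquad
 \sum_{n\geq0}\frac{r(n)}{(1+|n-m|)^{7/4}}\leq M\sqrt m.
\end{equation}

\begin{lemma}\label{lem:regular}
The lower relative density in $\cS$ of the $M$-regular integers tends to one
as $M\to\infty$.
\end{lemma}

\begin{proof}
Let $m$ be uniform in $\cS\cap(X,2X]$. By
\cite[Lemmas~3.1 and~5.1 and Section~6]{Lutsko}, each of $r(m)/\sqrt m$,
$m-\lambda_m$ and $\lambda_m-m_-$ converges in law, as $X\to\infty$, to an
almost surely positive variable. This handles the first two conditions.
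Since $\cS$ has positive density and $\sum_{n\leq Y}r(n)\ll Y^{3/2}$, the sum
in the third condition has mean
\[
 \ll X^{-1}\sum_{n\leq4X}r(n)+\sum_{n>4X}r(n)n^{-7/4}\ll\sqrt X.
\]
Apply Markov's inequality and sum over dyadic ranges.
\end{proof}

Grouping \eqref{eq:green} by spheres gives the orthogonal expansion
\begin{equation}\label{eq:expansion}
 Z_m=\sum_{l\in\Z}\alpha_l^{(m)}Y_{m+l},\qquad
 \alpha_l^{(m)}:=\frac{\sqrt{r(m+l)}}{\sqrt{D_m}\,(\lambda_m-m-l)},\qquad
 \sum_l\bigl(\alpha_l^{(m)}\bigr)^2=1,
\end{equation}
where $\alpha_l^{(m)}:=0$ if $m+l\notin\cS$. The gaps in $\cS$ are at most
three. For $M$-regular $m$ and $n\in\cS$, we therefore have
$|n-\lambda_m|\asymp_M1+|n-m|$, and \eqref{eq:regular} gives
\begin{equation}\label{eq:tail}
 D_m\asymp_M\sqrt m,\qquad
 \sum_l\bigl(\alpha_l^{(m)}\bigr)^2(1+|l|)^{1/4}\ll_M1.
\end{equation}

\subsection{Lattice points on spheres}\label{sec:spheres}
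Write $n=4^an_0\in\cS$ with $4\nmid n_0$, so that $\cE_n=2^a\cE_{n_0}$. The
integers with $4^a>\log n$ have density zero. As $n\to\infty$ through the
remaining elements of $\cS$, the following are known.
\begin{enumerate}[label=(S\arabic*),leftmargin=3em]
\item $r(n)=n^{1/2+o(1)}$, by the theorems of Gauss and Siegel.
\item The sets $\cE_n/\sqrt n$ equidistribute on the unit sphere
\cite{Duke,DSP}.
\item The number of solutions of $v_1+v_2+v_3+v_4=0$ in $\cE_n$ with no
vanishing proper subsum is $O_\varepsilon(r(n)^{7/4+\varepsilon})$ \cite{BM}.
\end{enumerate}
We also need Jarn\'ik's elementary bound: for $\xi\neq0$ and any $n'$,
\begin{equation}\label{eq:circle}
 \#\{v\in\cE_n:\xi-v\in\cE_{n'}\}\ll n^{1/3}.
\end{equation}
Indeed, these points lie on a circle of radius $R\leq\sqrt n$. Three of them
span a triangle of area at least $1/2$, so an arc containing three of them
has length $\gg R^{1/3}$.

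\section{Reduction of a cluster to a matrix}\label{sec:cluster}

\begin{lemma}\label{lem:cluster}
Fix $k$, $c$ and $M$, and let $m\to\infty$ through $M$-regular integers.
Then the conclusions of Theorem~\ref{thm:wigner}(i) hold. Moreover, for each
real normalized eigenfunction $\psi$ with eigenvalue $\Lambda_{m,j}$ there is a
unit vector $u\in\R^k$ such that
\begin{equation}\label{eq:vector}
 \bigl|(W_m-\theta_j(W_m))u\bigr|+
 \Bigl\|\psi-\sum_iu_iZ_m(\cdot-x_i)\Bigr\|_2\longrightarrow0
\end{equation}
in probability, uniformly in $j$ and $\psi$.
\end{lemma}

\begin{proof}
Suppress the subscript $m$. Fix $T>1$ and put $w:=\lambda+t/\sqrt D$ with
$|t|\leq T$. Since $D\to\infty$, we have $|n-w|=(1+o(1))|n-\lambda|$ uniformly
for $n\in\cS$. Thus $G'(w)=(1+o(1))D$, and Parseval gives
$\|\partial_w^ag_w\|_2\ll_M\sqrt D$ for $a\leq2$. Integrating in $w$, we obtain
\begin{equation}\label{eq:sup}
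 \Bigl\|\sup_{|t|\leq T}|g_w-g_\lambda|\Bigr\|_2\ll_{M,T}1,\qquad
 \Bigl\|\sup_{|t|\leq T}|\partial_wg_w|\Bigr\|_2\ll_{M,T}\sqrt D.
\end{equation}
Each difference $x_i-x_j$ with $i\neq j$ is uniform, $G(\lambda)=0$, and
$c_i/\sqrt D\to0$. Hence, uniformly for $|t|\leq T$ and in probability,
\begin{equation}\label{eq:linear}
 D^{-1/2}\Gamma(w)=tI-W+o(1),\qquad D^{-1}\Gamma'(w)=I+o(1).
\end{equation}

By Weyl's inequality, the $j$th largest eigenvalue of $D^{-1/2}\Gamma(w)$ is
$t-\theta_j(W)+o(1)$. On the event $\|W\|\leq T-1$, it therefore vanishes at
some $t=\theta_j(W)+o(1)$. By monotonicity it has no other zero in $(m_-,m)$.
Since $\E\tr W^2=k(k-1)$, letting $T\to\infty$ proves the first assertion.

By \eqref{eq:eigenspace}, we can write
$\psi=-(u\cdot\Gamma'(w)u)^{-1/2}\sum_iu_ig_w(\cdot-x_i)$, where
$w=\Lambda_{m,j}$ and $u$ is a unit vector in $\ker\Gamma(w)$. Now
\eqref{eq:vector} follows from \eqref{eq:sup} and \eqref{eq:linear}.
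\end{proof}

\section{Sums of four lattice points}\label{sec:sieve}

The arithmetic input to the proof is the following estimate.

\begin{proposition}\label{prop:four}
There is a set $\cN\subset\cS$, with $\cS\setminus\cN$ of density zero, such
that \textup{(S1)--(S3)} hold along $\cN$ and
\[
 \int_{\T^3}Y_n^4\longrightarrow3,\qquad
 \max_{\xi\neq0}\bigl|\widehat{Y_n^4}(\xi)\bigr|\longrightarrow0
 \qquad(n\to\infty,\ n\in\cN).
\]
\end{proposition}

The vector $\xi$ may be divisible by every small prime, so the sieve must use
moduli that grow with $n$. We first prove the necessary equidistribution, by
Hecke's argument for cusp forms. For $a\in(\Z/q\Z)^3$, put
$r(n;a):=\#\{v\in\cE_n:v\equiv a\pmod q\}$.

\begin{lemma}\label{lem:hecke}
Let $q$ be odd and squarefree. If $|a|^2\equiv|a'|^2\pmod q$ and this residue
is coprime to $q$, then
\[
 \sum_{n\leq2X}|r(n;a)-r(n;a')|^2\ll q^6X^{3/2}.
\]
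\end{lemma}

\begin{proof}
Put $\Theta_a(z):=\sum_{v\equiv a\ (q)}e(z|v|^2)$ and let $\im z=1/X$. By
Dirichlet's theorem, $z=h/l+\tau$ with $(h,l)=1$, $1\leq l\leq\sqrt X$ and
$|\operatorname{Re}\tau|\leq1/(l\sqrt X)$. In particular,
$y:=(Xl^2|\tau|^2)^{-1}\geq1/2$. Poisson summation modulo $lq$ gives
\[
 \Theta_a(z)=\frac{(-2i\tau)^{-3/2}}{(lq)^3}\sum_{u\in\Z^3}T_a(u)\,
 e\Bigl(-\frac{|u|^2}{4\tau l^2q^2}\Bigr),\qquad
 T_a(u):=\sum_{\substack{v\bmod lq\\v\equiv a\ (q)}}
 e\Bigl(\frac{h|v|^2}l+\frac{u\cdot v}{lq}\Bigr).
\]
The sum $T_a(u)$ is a product of three Gauss sums modulo $l$ with leading
coefficient $hq^2$. Each has squared modulus at most $l\gcd(2q^2,l)$, so
$|T_a(u)|\ll q^3l^{3/2}$. The terms with $u\neq0$ therefore contribute
\[
 \ll(Xy)^{3/4}\sum_{u\neq0}e^{-\pi|u|^2y/(2q^2)}
 \ll(Xy)^{3/4}(q^2/y)^{3/2}\ll q^3X^{3/4}.
\]

We claim that $T_a(0)=T_{a'}(0)$. For $p\mid q$, Hensel's lemma lifts $a,a'$
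to vectors in $\Z_p^3$ with the same unit norm. One of $a-a'$ and $a+a'$ has
unit norm, and the reflection in that vector sends $a$ to $\pm a'$. By the
Chinese remainder theorem there is an orthogonal matrix modulo $lq$ that
sends $a$ to $a'$ modulo $q$. Changing variables proves the claim.

Thus $|\Theta_a-\Theta_{a'}|\ll q^3X^{3/4}$ on the line $\im z=1/X$, and
Parseval's identity completes the proof.
\end{proof}

The next lemma contains the local obstruction and its probability. Let
$\Sigma_q(n)$ be the set of $a\in(\Z/q\Z)^3$ with $|a|^2\equiv n$. Let
$\mathcal C_p$ be the set of the $p^2-1$ nonzero vectors $t\in(\Z/p\Z)^3$ with
$|t|^2\equiv0$.

\begin{lemma}\label{lem:local}
Suppose that $p\geq11$ and $\chi_p(-n)=-1$.
\begin{enumerate}
\item No sum of two points of $\Sigma_p(n)$ lies in $\mathcal C_p$.
\item If $\xi\not\equiv0\pmod p$ and $v,v'$ are independent and uniform in
$\Sigma_p(n)$, then $\xi-v-v'\in\mathcal C_p$ with probability at least $1/(2p)$.
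\end{enumerate}
\end{lemma}

\begin{proof}
We work over $\Z/p\Z$. Suppose $t=v+v'\in\mathcal C_p$. From
$|t-v|^2=|v|^2$ we get $v\in t^\perp$. The form $|\cdot|^2$ has discriminant
one, and a hyperbolic plane has discriminant $-1$. Hence $t^\perp$ is spanned
by $t$ and a vector of norm $-1$. It follows that $-n=-|v|^2$ is a square,
which is a contradiction.

For (ii), let $|s|^2\notin\{0,4n\}$. The representations $s=v+v'$ are given by
$v=s/2+f$, where $f\in s^\perp$ and $|f|^2=n-|s|^2/4\neq0$. The plane
$s^\perp$ is nondegenerate, so there are $p\pm1$ of them. For
$t\in\mathcal C_p$ we have $|\xi-t|^2=|\xi|^2-2\xi\cdot t$. The two excluded
values thus confine $t$ to two affine planes, each containing at most $2p$
points of $\mathcal C_p$. Since $\#\Sigma_p(n)=p^2+p\chi_p(-n)=p^2-p$, the
probability is at least
\[
 \frac{(p^2-1-4p)(p-1)}{(p^2-p)^2}\geq\frac1{2p}.\qedhere
\]
\end{proof}

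\begin{proof}[Proof of Proposition~\ref{prop:four}]
We remove $o(X)$ integers from each dyadic range $(X,2X]$. First remove those
excluded in Section~\ref{sec:spheres}. Put $P:=X^{1/1000}$.

\emph{Equidistribution.}
There are at most $P^{14}$ triples $(q,a,a')$ as in Lemma~\ref{lem:hecke} with
$q\leq P^2$. For each of them, the inequality $|r(n;a)-r(n;a')|\leq X^{1/3}$
fails for $O(P^{12}X^{5/6})$ integers $n$. Remove all these integers. For the
remaining $n$ and all odd squarefree $q\leq P^2$ coprime to $n$, the reduction
of a uniform point of $\cE_n$ is within total variation distance
\begin{equation}\label{eq:TV}
 q^3X^{1/3}/r(n)\leq X^{-1/7}
\end{equation}
of the uniform law on $\Sigma_q(n)$. Here we used (S1), with $X$ large.

\emph{The sieving primes.}
The sum $\sum_{11\leq p\leq P}\chi_p(-n)/p$ has mean square $O(1)$ over
$n\in(X,2X]$, by orthogonality of characters. Remove the $n$ for which its
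modulus exceeds $(\log\log X)^{1/2}$. Fix a remaining $n\in\cS$ and a vector
$\xi$ with $0<|\xi|\leq4\sqrt n$; for longer vectors the Fourier coefficient vanishes.
Put
\[
 \mathcal P:=\{11\leq p\leq P:\chi_p(-n)=-1,\ \xi\not\equiv0\ (p)\}.
\]
The prime divisors of a nonzero integer of size $O(X)$ have reciprocal sum
$O(\log\log\log X)$. Applying this to $n$ and to a nonzero coordinate of $\xi$
gives
\[
 \sum_{p\in\mathcal P}\frac1p\geq\Bigl(\frac12-o(1)\Bigr)\log\log X,
\]
uniformly in $n$ and $\xi$.

\emph{The sieve.}
Let $v,v'$ be independent and uniform in $\cE_n$, and let $N$ count the
$p\in\mathcal P$ with $\xi-v-v'\in\mathcal C_p$ modulo $p$. Let $\mu$ be the
sum over $\mathcal P$ of the probabilities in Lemma~\ref{lem:local}(ii), so
that $\mu\gg\log\log X$. Under the uniform law on $\Sigma_{pp'}(n)$, the
reductions modulo distinct primes $p,p'$ are independent. Hence \eqref{eq:TV} gives
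$\E(N-\mu)^2\leq\mu+O(P^2X^{-1/7})$. By Lemma~\ref{lem:local}(i) and
Chebyshev's inequality,
\begin{equation}\label{eq:sieve}
 \PP(\xi-v-v'\in\cE_n+\cE_n)\leq\PP(N=0)\ll(\log\log X)^{-1}.
\end{equation}

\emph{Multiplicities.}
Write $r:=r(n)$ and $R(s):=\#\{(v,v')\in\cE_n^2:v+v'=s\}$. Then
\[
 r^2\,\widehat{Y_n^4}(\xi)=\sum_sR(s)R(\xi-s).
\]
The terms $s=0$ and $s=\xi$ contribute $O(rn^{1/3})=o(r^2)$, by
\eqref{eq:circle}. For $s\neq0$, split $R=R_1+R_2$ with $R_1:=\min(R,2)$.
Two representations of $s$ that differ by more than their order give a
solution counted in (S3). Consequently
\[
 \sum_{s\neq0}R_1(s)^2\leq2r^2,\qquad
 \sum_{s\neq0}R_2(s)^2\leq\sum_{s\neq0}R(s)(R(s)-2)_+=o(r^2).
\]
By Cauchy--Schwarz, the terms involving $R_2$ contribute $o(r^2)$. Finally,
$\sum_sR_1(s)R_1(\xi-s)$ is at most $2r^2$ times the left side of
\eqref{eq:sieve}. This proves the second limit. The first follows from (S3),
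since there are $3r^2+O(r)$ solutions with a vanishing subsum.
\end{proof}

By a diagonal argument, there is a set $\cN'\subset\cS$ of full relative
density with the following property: for each $l\in\Z$, all large $m\in\cN'$
satisfy $m+l\notin\cS\setminus\cN$. Let $\cR_M$ be the set of $M$-regular
elements of $\cN'$.

\section{The limiting array}\label{sec:array}

Fix $M$ and a finite set $\cY\subset\R^3$ with $0\in\cY=-\cY$. Let
$x_1,x_2,\ldots$ be an infinite sequence of independent uniform points. For
$i\neq j$, define $A_{ij}^{(m)}\in\R^{\Z\times\cY}$ by
\[
 A^{(m)}_{ij}:=A^{(m)}(x_i-x_j),\qquad
 A^{(m)}(x)(l,y):=Y_{m+l}(x+y/\sqrt m).
\]
Since $Y_n$ is even, $A_{ji}^{(m)}(l,y)=A_{ij}^{(m)}(l,-y)$. All coordinates
have second moment at most one, so these arrays are tight.

Given a sequence $m\to\infty$ in $\cR_M$, pass to a subsequence along which
the array converges in law to some $(A_{ij})$, each $\alpha_l^{(m)}$ converges
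to some $\alpha_l$, and each indicator $\ind_\cS(m+l)$ converges to some
$\iota_l$. By \eqref{eq:expansion} and \eqref{eq:tail},
\begin{equation}\label{eq:alpha}
 \sum_l\iota_l\alpha_l^2=1,\qquad \sum_l\alpha_l^2(1+|l|)^{1/4}\ll_M1.
\end{equation}

The law of $(A_{ij})$ is invariant under permutations of the vertices, and
subarrays on disjoint sets of vertices are independent. The Aldous--Hoover
theorem \cite[Theorem~7.22 and Lemma~7.35]{Kallenberg} states that such an
array can be realized as
\begin{equation}\label{eq:AH}
 A_{ij}=f(U_i,U_j,U_{\{i,j\}}),
\end{equation}
where $f$ is measurable and all the $U_i$ and $U_{\{i,j\}}$ are independent and
uniform on $[0,1]$. Put $\cU:=\sigma(U_1,U_2,\ldots)$. Given $\cU$, the entries
belonging to distinct unordered pairs are independent.

The variables $U_i$ have no counterpart that we can follow along the
subsequence. We therefore express conditioning on them in terms of the array.
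Let $\cG$ be the completed $\sigma$-field generated by the $A_{ij}$ with
$\{i,j\}\neq\{1,2\}$.

\begin{lemma}\label{lem:conditioning}
The conditional laws of $A_{12}$ given $\cU$ and given $\cG$ agree almost surely.
\end{lemma}

\begin{proof}
Let $\varphi$ be real and measurable with $|\varphi|\leq1$, and put
$K(u,u'):=\int_0^1\varphi(f(u,u',t))\,dt$. By \eqref{eq:AH},
\[
 \E[\varphi(A_{12})\mid\cU\vee\cG]=\E[\varphi(A_{12})\mid\cU]=K(U_1,U_2).
\]
It suffices to show that this variable is $\cG$-measurable. Regard $K$ as a
Hilbert--Schmidt operator of norm at most one. For $a\geq1$, average
\[
 \varphi(A_{1i_1})\varphi(A_{i_2i_1})\varphi(A_{i_2i_3})\cdots
 \varphi(A_{i_{2a}i_{2a-1}})\varphi(A_{i_{2a}2})
\]
over distinct $i_1,\ldots,i_{2a}\in\{3,\ldots,N\}$. Terms with disjoint index
sets are independent given $(U_1,U_2)$. As $N\to\infty$, the average therefore
converges in $L^2$ to the kernel of $K(K^*K)^a$ evaluated at $(U_1,U_2)$. This
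limit is $\cG$-measurable. The operators $K-K(I-K^*K)^b$ are linear
combinations of the $K(K^*K)^a$ with $a\geq1$, and they converge to $K$ in
Hilbert--Schmidt norm as $b\to\infty$.
\end{proof}

\begin{lemma}\label{lem:transfer}
Let $\varphi:\R^{\Z\times\cY}\to\R$ be continuous, and put
$P_m:=\varphi\circ A^{(m)}$. Suppose that
\[
 \widehat P_m(0)\longrightarrow\beta,\qquad
 \sup_{\xi\neq0}|\widehat P_m(\xi)|\longrightarrow0.
\]
If $\varphi\geq0$, then $\E[\varphi(A_{12})\mid\cU]\leq\beta$ almost surely. If
the $P_m$ are bounded in $L^2$, then $\E[\varphi(A_{12})\mid\cU]=\beta$ almost
surely, whatever the sign of $\varphi$.
\end{lemma}

\begin{proof}
Let $\Psi$ be a finite product of bounded, continuous, nonnegative functions of
single entries $A_{ij}$ with $\{i,j\}\neq\{1,2\}$. Let $\Psi_m$ be the same
function of $A^{(m)}$. For fixed $x_3,x_4,\ldots$, it has the form
$a(x_1)b(x_2)$ with $a,b$ uniformly bounded. Parseval gives
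\[
 \iint P_m(x_1-x_2)a(x_1)b(x_2)\,dx_1dx_2
 =\sum_\xi\widehat P_m(\xi)\widehat a(-\xi)\widehat b(\xi)
 =\beta\,\widehat a(0)\widehat b(0)+o(\|a\|_2\|b\|_2).
\]
Thus $\E[P_m(x_1-x_2)\Psi_m]\to\beta\,\E\Psi$. In the first case Fatou's lemma
gives $\E[\varphi(A_{12})\Psi]\leq\beta\,\E\Psi$. In the second, uniform
integrability gives equality. By approximation in each factor, the same
relation holds when $\Psi$ is the indicator of a measurable rectangle. It
extends to finite disjoint unions of rectangles, and then to $\cG$ by the
monotone class theorem. Now apply Lemma~\ref{lem:conditioning}.
\end{proof}

\begin{proposition}\label{prop:array}
Along the subsequence, the array
$\bigl(Z_m(x_i-x_j+y/\sqrt m)\bigr)_{i\neq j,\,y\in\cY}$ converges in law to
\[
 Z_{ij}(y):=\sum_l\alpha_lA_{ij}(l,y).
\]
Given $\cU$, the vectors $Z_{ij}(\cdot)$ with $i>j$ are independent, and almost
surely
\begin{equation}\label{eq:moments}
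 \E[Z_{ij}(y)\mid\cU]=0,\quad
 \E[Z_{ij}(y)Z_{ij}(y')\mid\cU]=\frac{\sin|y-y'|}{|y-y'|},\quad
 \E[|Z_{ij}(y)|^\gamma\mid\cU]\leq C_M.
\end{equation}
\end{proposition}

\begin{proof}
We apply Lemma~\ref{lem:transfer} three times. Coordinates with $\iota_l=0$
vanish. For the others, $m+l\in\cN$ for all large $m$.

The function $Y_{m+l}(\cdot+y/\sqrt m)$ has mean zero, and its Fourier
coefficients have modulus at most $r(m+l)^{-1/2}$. Hence
$\E[A_{12}(l,y)\mid\cU]=0$.

The product of two such functions is bounded in $L^2$ by
Proposition~\ref{prop:four}. By \eqref{eq:circle} and (S1), its Fourier
coefficients at $\xi\neq0$ are $O(m^{-1/6+o(1)})$. Its mean is zero if
$l\neq l'$. If $l=l'$, its mean is the average of $e^{iv\cdot(y-y')/\sqrt m}$
over $\cE_{m+l}$. Thus (S2) gives
\[
 \E[A_{12}(l,y)A_{12}(l',y')\mid\cU]
 =\iota_l\,\ind_{\{l=l'\}}\frac{\sin|y-y'|}{|y-y'|}.
\]

Finally, translation does not change the moduli of Fourier coefficients, so
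Proposition~\ref{prop:four} gives $\E[A_{12}(l,y)^4\mid\cU]\leq3$.

The series defining $Z_{ij}(y)$ is therefore orthogonal. The terms with
$|l|>L$ have norm $O_M(L^{-1/8})$ in $L^2$, both in this series and in
\eqref{eq:expansion}. This proves convergence in law. Conditional
independence follows from \eqref{eq:AH}, and \eqref{eq:alpha} gives the first
two identities in \eqref{eq:moments}.

For the last estimate, let $S_J$ be the part of the series with
$J\leq1+|l|<2J$, where $J$ is a power of two. With all norms conditional on
$\cU$, \eqref{eq:alpha} yields
\[
 \|S_J\|_2\ll_MJ^{-1/8},\qquad
 \|S_J\|_4\leq3^{1/4}\sum_{J\leq1+|l|<2J}|\alpha_l|\ll_MJ^{3/8}.
\]
Since $1/\gamma=\frac45\cdot\frac12+\frac15\cdot\frac14$, H\"older's inequality
gives $\|S_J\|_\gamma\ll_MJ^{-1/40}$. This is summable over $J$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wigner}]
By Lemma~\ref{lem:regular}, we can take $\cR:=\cR_M$ with $M$ large in terms of
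$\varepsilon$. Part (i) is contained in Lemma~\ref{lem:cluster}. By
Proposition~\ref{prop:array}, $W_m$ converges along a subsequence to the matrix
with off-diagonal entries $Z_{ij}(0)$. Its conditional law given $\cU$ belongs
almost surely to $\cW_k(C_M)$.
\end{proof}

\section{Wigner matrices with zero diagonal}\label{sec:rmt}

In this section $C$ is fixed, $W$ has a law in $\cW_k(C)$, and
$H:=W/\sqrt k$. The law may vary arbitrarily with $k$, so all limits are
uniform over $\cW_k(C)$. Let $\Sine$ be the bulk point process of the GOE with
intensity one. It is simple and stationary, and its gap law is $\mu_\GOE$.
Its cluster functions decay at infinity, so it is ergodic; see \cite{Mehta}.

\begin{proposition}\label{prop:rmt}
As $k\to\infty$, the following hold.
\begin{enumerate}
\item For every $E\in(-2,2)$, the points $k\rho_\scl(E)(\theta_j(H)-E)$
converge in law to $\Sine$.
\item For every $\kappa>0$, with overwhelming probability all unit eigenvectors
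$u$ of $H$ with eigenvalue in $[\kappa-2,2-\kappa]$ satisfy
$\|u\|_\infty<k^{-1/3}$.
\end{enumerate}
\end{proposition}

For a symmetric matrix $V$, put
\[
 R_V(z):=(V-z)^{-1},\qquad s_V(z):=k^{-1}\tr R_V(z),\qquad
 |R_V(z)|_\infty:=\max_{i,j}|R_V(z)_{ij}|.
\]
Let $s_\scl$ be the Stieltjes transform of $\rho_\scl$. Fix $\delta:=1/1000$ and
set
\[
 \mathcal D_\kappa:=\{E+i\eta:|E|\leq2-\kappa,\ k^{-1+\delta}\leq\eta\leq1\}.
\]
Let $\mathsf G$ be a GOE matrix with off-diagonal variance $1/k$. We use two
published results.

\begin{enumerate}[label=(R\arabic*),leftmargin=3em]
\item (Aggarwal \cite[Section~2]{Aggarwal}.) Let $V$ be real symmetric. Suppose
that its entries on and above the diagonal are independent and centered, with
variance $1/k$ and $\E|\sqrt kV_{ij}|^\gamma\leq C$. Then there is
$K=K(C,\kappa)\geq1$ such that, with overwhelming probability,
$|R_V|_\infty\leq K$ and $s_V=s_\scl+o(1)$ uniformly on $\mathcal D_\kappa$.

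\item (Landon--Sosoe--Yau \cite[Theorem~2.2]{LSY}.) Let $V$ be a deterministic
real symmetric matrix with $\|V\|\leq k^2$. Suppose that
$\im s_V(E'+i\eta)\asymp1$ for $E'$ in a fixed neighborhood of $E$ and
$k^{-1+\delta}\leq\eta\leq10$. Let $t\asymp k^{-1+2\delta}$, and let $\rho_t$ be
the density of the free convolution of the spectral measure of $V$ with the
semicircle law of variance $t$. Then all correlation functions of the points
$k\rho_t(E)(\theta_j(V+\sqrt t\,\mathsf G)-E)$ converge weakly to those of
$\Sine$.
\end{enumerate}

We also use the Ward identity $\sum_l|R_{il}|^2=\im R_{ii}/\eta$, where
$R=R_V(E+i\eta)$. It implies $|\partial_\eta R_{ij}|\leq|R|_\infty/\eta$, and
hence
\begin{equation}\label{eq:monotone}
 |R_V(E+i\eta')|_\infty\leq(\eta/\eta')\,|R_V(E+i\eta)|_\infty
 \qquad(0<\eta'\leq\eta).
\end{equation}

\begin{lemma}\label{lem:diagonal}
The conclusion of \textup{(R1)} holds for $H$, with $K+1$ in place of $K$.
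\end{lemma}

\begin{proof}
Let $d_1,\ldots,d_k$ be uniform on $\{\pm k^{-1/2}\}$, independent of each
other and of $H$. Then (R1) applies to $V:=H+\diag(d_l)$. Fix
$z=E+i\eta\in\mathcal D_\kappa$, and condition on a value of $H$ with
$|R_H(z)|_\infty\leq K+1$. We claim that, with overwhelming probability,
\begin{equation}\label{eq:claim}
 |R_V(z)-R_H(z)|_\infty\leq k^{-\delta/8}.
\end{equation}

Insert the $d_l$ one at a time, in uniformly random order, and stop if a
resolvent entry exceeds $K+2$ in modulus. If $R$ is the current resolvent,
inserting $d_l$ changes $R_{ij}$ by
\[
 -\frac{d_lR_{il}R_{lj}}{1+d_lR_{ll}}=O(k^{-1/2}).
\]
Given $l$ and the past, the mean and the second moment of this increment are
both $O(k^{-1}(|R_{il}|^2+|R_{lj}|^2))$. After $a$ steps, the next index is
uniform among $k-a$ choices. By the Ward identity, the conditional mean and
second moment are then $O(1/(k\eta(k-a)))$. Their sums over $a$ are
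$O(k^{-\delta}\log k)$. Freedman's martingale inequality and a union bound over
$i,j$ show that, with overwhelming probability, no entry ever moves by more than
$k^{-\delta/8}$. In particular the process does not stop, and \eqref{eq:claim}
follows.

Apply this on a grid of mesh $k^{-3}$ in $\mathcal D_\kappa$. The resolvents
are $k^2$-Lipschitz there, and $|R_H|_\infty\leq1$ when $\eta=1$. Whenever
$|R_H|_\infty\leq K+1$ at a grid point, (R1) and \eqref{eq:claim} improve this
to $K+o(1)$. The weaker bound then holds at the next grid point below. By
induction, \eqref{eq:claim} holds on the whole grid, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rmt}]
If $Hu=Eu$, then $u_i^2\leq\eta\im R_H(E+i\eta)_{ii}$. Taking
$\eta=k^{-1+\delta}$ in Lemma~\ref{lem:diagonal} proves (ii).

For (i), put $t:=k^{-1+2\delta}$ and
$H_s:=e^{-s/2}H+\sqrt{1-e^{-s}}\,\mathsf G$ for $0\leq s\leq t$, with $\mathsf G$
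independent of $H$.

\emph{The endpoint.}
By Lemma~\ref{lem:diagonal}, the matrix $V:=e^{-t/2}H$ satisfies the hypotheses
of (R2) with probability tending to one; the range $1\leq\eta\leq10$ follows
from $\eta=1$ by Harnack's inequality. Put $t':=1-e^{-t}$. The Stieltjes
transform $s_*$ of $\rho_{t'}$ satisfies $s_*(z)=s_V(z+t's_*(z))$ and
$|s_*|\leq t'^{-1/2}$. Let $z=E+i\eta$ with $0<\eta\leq1/2$. If $\eta=1/2$, or if
$\im s_*(z)\geq\frac12\im s_\scl(z)$, then $z+t's_*(z)$ lies in
$\mathcal D_\kappa$ for a suitable $\kappa$, and so $s_*(z)=s_\scl(z)+o(1)$.
Continuity in $\eta$ gives $\rho_{t'}(E)=\rho_\scl(E)+o(1)$. Since $\Sine$ is
determined by its correlation functions, (i) holds for $H_t$.

\emph{Derivative bounds.}
It remains to show that $\E F(H_t)-\E F(H_0)\to0$ for
\[
 F(V):=\Psi\bigl(\tr\varphi(k(V-E))\bigr),
\]
where $\varphi\in C_c^\infty(\R)$ and $\Psi$ is smooth and bounded with bounded
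derivatives. Put $\eta_0:=k^{-1+3\delta}$. Call $V$ \emph{good} if
$|R_V(E'+i\eta_0)|_\infty$ is bounded by a suitable constant for all $E'$ in a
fixed neighborhood of $E$. By the resolvent expansion, changing one entry and
its transpose by $O(k^{-\delta})$ changes that bound by $o(1)$.

Lemma~\ref{lem:diagonal} applies to the off-diagonal part of $H_s$, uniformly in
$s$. With overwhelming probability the diagonal has norm at most
$k^{-1+2\delta}=o(\eta_0)$. By the resolvent and Ward identities, it then changes
the resolvent entries at height $\eta_0$ by $o(1)$. Thus $H_s$ is good with
overwhelming probability.

The Helffer--Sj\"ostrand formula reads
\[
 \tr\varphi(k(V-E))=\frac1\pi\int_\C\bar\partial\widetilde\varphi(\zeta)\,
 s_V(E+\zeta/k)\,d^2\zeta,
\]
where the extension $\widetilde\varphi$ has compact support and
$|\bar\partial\widetilde\varphi(\zeta)|\ll|\im\zeta|^4$. Let $\partial$ be the
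derivative in one independent entry of $V$. Then
$|\partial^as_V|\ll|R_V|_\infty^{a+1}$. For good $V$, \eqref{eq:monotone} gives
$|R_V(E+\zeta/k)|_\infty\ll k^{3\delta}/|\im\zeta|$, and therefore
\begin{equation}\label{eq:derivatives}
 |\partial^aF(V)|\ll k^{18\delta}\qquad(1\leq a\leq3).
\end{equation}
For every $V$ these derivatives are $O(k^6)$, so the exceptional events will be
negligible.

\emph{The comparison.}
Writing $h_{ij}$ for the entries of $H_s$, the Ornstein--Uhlenbeck equation gives
\begin{equation}\label{eq:OU}
 \frac d{ds}\E F(H_s)=\frac12\sum_{i\leq j}
 \E\Bigl[\frac{1+\ind_{\{i=j\}}}k\,\partial_{ij}^2F-h_{ij}\,\partial_{ij}F\Bigr].
\end{equation}
The diagonal terms contribute $O(k^{20\delta})$ in total. Fix $i<j$, put
$h:=h_{ij}$, and let $f(\tau)$ be the expectation of $\partial_{ij}F$ when $h$ is
replaced by $\tau$. The event $|h|\leq k^{-\delta}$ has probability at least
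$1/2$ and is independent of the other entries. With overwhelming probability
those entries therefore make the matrix good for some $|\tau|\leq k^{-\delta}$,
and hence, after enlarging the constant, for all such $\tau$. It follows that
$f,f',f''=O(k^{18\delta})$ on this interval.

On $\{|h|\leq k^{-\delta}\}$ use Taylor's formula and $|h|^3\leq|h|^\gamma$. On the
complement use \eqref{eq:derivatives} for $H_s$ itself, and
$|h|+h^2\ll k^{2\delta}|h|^\gamma$. Since $\E h=0$, $\E h^2=1/k$ and
$\E|h|^\gamma\ll k^{-\gamma/2}$, we obtain
\[
 \E[hf(h)]=\frac{f'(0)}k+O(k^{20\delta-\gamma/2}),\qquad
 \frac1k\E f'(h)=\frac{f'(0)}k+O(k^{20\delta-3/2}).
\]
The main terms cancel in \eqref{eq:OU}. Summing and integrating gives
\[
 |\E F(H_t)-\E F(H_0)|\ll t\,k^{2-\gamma/2+20\delta}=k^{-1/9+22\delta}
 \longrightarrow0.\qedhere
\]
\end{proof}

\section{Convergence of the spacing measures}\label{sec:spacing}

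For a symmetric $k\times k$ matrix $W$, put
$\xi_j(W):=kF_\scl(\theta_j(W)/\sqrt k)$, and let $\nu(W)$ be the empirical
measure of the $k-1$ consecutive gaps between these points. It depends
continuously on $W$.

\begin{corollary}\label{cor:spacing}
Uniformly over $\cW_k(C)$, we have $\E\,d(\nu(W),\mu_\GOE)\to0$ as $k\to\infty$.
Moreover, the expected proportion of indices $j$ for which $\theta_j(W)$ is
simple, with a unit eigenvector satisfying $\|u\|_\infty<k^{-1/3}$, tends to one.
\end{corollary}

\begin{proof}
Let $\tau$ be uniform on $[0,k]$ and independent of $W$, and put
$\Xi:=\sum_j\delta_{\xi_j-\tau}$. Proposition~\ref{prop:rmt}(i) and dominated
convergence in $\tau/k$ show that $\Xi$ converges in law to $\Sine$. Let $P_W$ be
the conditional law of $\Xi$ given $W$. The random measures $P_W$ are tight,
since their means converge. A fixed translation changes $P_W$ by $O(1/k)$ in
total variation. Every limit in law of $P_W$ is therefore almost surely
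stationary, and its mean is the law of $\Sine$. An ergodic law is extremal among
stationary laws, so $P_W$ converges in probability to the law of $\Sine$.

We have $\E\,\Xi([0,1])\leq1$, and the limiting count has mean one. Hence
$\E\,\Xi([0,1])\to1$, and these counts are uniformly integrable. For
$\varphi\in C_c([0,\infty))$, consider the sum, over the points of $\Xi$ in
$[0,1]$, of $\varphi$ at the following gap. This functional is bounded by
$\|\varphi\|_\infty\Xi([0,1])$ and is almost surely continuous at $\Sine$. Its
$P_W$-mean thus converges in probability:
\[
 \frac1k\sum_{j<k}\min(1,\xi_j)\,\varphi(\xi_{j+1}-\xi_j)
 \longrightarrow\int\varphi\,d\mu_\GOE.
\]
The factors $\min(1,\xi_j)$ can be removed, because their expected average is
$\E\,\Xi([0,1])\to1$. This proves the first assertion.

Since $\mu_\GOE(\{0\})=0$, all but $o(k)$ eigenvalues are simple, in expectation.
Restricting $\tau/k$ to a compact subinterval of $(0,1)$ and using Fatou's lemma
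shows that the expected proportion of the $\theta_j/\sqrt k$ outside
$[\kappa-2,2-\kappa]$ is small when $\kappa$ is small and $k$ is large. Now apply
Proposition~\ref{prop:rmt}(ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:goe}]
Let $\cR$ and $C$ be given by Theorem~\ref{thm:wigner} for some $\varepsilon>0$,
and fix $k$ and $c$. Every sequence $m\to\infty$ in $\cR$ has a subsequence along
which $\nu_m$ converges in law to $\nu(W)$, where the law of $W$ is a mixture of
laws in $\cW_k(C)$. Consequently
\[
 \limsup_{m\to\infty,\ m\in\cR}\E\,d(\nu_m,\mu_\GOE)
 \leq\sup_{\cW_k(C)}\E\,d(\nu(W),\mu_\GOE).
\]
The constant $C$ is independent of $k$, so the right side tends to zero as
$k\to\infty$, by Corollary~\ref{cor:spacing}. The integers outside $\cR$
contribute $O(\varepsilon)$ to the average in \eqref{eq:goe}. Let
$\varepsilon\downarrow0$.
\end{proof}

\section{Random waves}\label{sec:waves}

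\begin{proof}[Proof of Theorem~\ref{thm:berry}]
Fix $M$, and choose $\cY$ containing $y_1,\ldots,y_b$. The variables
$\Delta_{m,j}$ are uniformly bounded. By Lemma~\ref{lem:regular}, it is enough to
prove that
\begin{equation}\label{eq:wavegoal}
 \lim_{k\to\infty}\ \limsup_{m\to\infty,\ m\in\cR_M}\
 \frac1k\sum_{j\leq k}\E\,\Delta_{m,j}=0.
\end{equation}
Fix $k$. Take a sequence attaining the upper limit, and pass to a subsequence as
in Section~\ref{sec:array}. Let $W$ be the limit of $W_m$.

Let $O_j$ be the open set of symmetric matrices whose $j$th eigenvalue is simple,
with unit eigenvectors $\pm u$ satisfying $\|u\|_\infty<k^{-1/3}$. Choose a
continuous function $0\leq\omega_j\leq1$, compactly supported in $O_j$, with
$\E\,\omega_j(W)\geq\PP(W\in O_j)-1/k$. By Corollary~\ref{cor:spacing},
\begin{equation}\label{eq:cutoff}
 \frac1k\sum_{j\leq k}\E\,\omega_j(W)\longrightarrow1\qquad(k\to\infty).
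\end{equation}
When $W_m\in O_j$, put $\psi_m:=\sum_{i\leq k}u_iZ_m(\cdot-x_i)$, which is defined
up to sign. On the support of $\omega_j$, the $j$th eigenvalue is separated from
the others by a fixed distance. Lemma~\ref{lem:cluster} and the Lipschitz property
of $\Phi$ therefore give
\begin{equation}\label{eq:replace}
 \E[\omega_j(W_m)\Delta_{m,j}]
 \leq\Bigl(\E\Bigl[\omega_j(W_m)\sum_\pm Q_m(\pm\psi_m)^2\Bigr]\Bigr)^{1/2}+o(1)
 \qquad(m\to\infty).
\end{equation}

Write the square as a double integral, using $x_{k+1}$ and $x_{k+2}$ as the
variables of integration in \eqref{eq:Q}. The expectation on the right is then
that of a bounded continuous function of the array on $k+2$ vertices. By
Proposition~\ref{prop:array}, it converges to
\begin{equation}\label{eq:rows}
 \E\Bigl[\omega_j(W)\sum_\pm\ \prod_{l=k+1}^{k+2}
 \Bigl(\Phi\Bigl(\Bigl(\pm\sum_{i\leq k}u_iZ_{li}(y_a)\Bigr)_{a\leq b}\Bigr)
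 -\E\,\Phi\bigl((B(y_a))_{a\leq b}\bigr)\Bigr)\Bigr].
\end{equation}

Condition on $\cU$ and on $W$. This fixes $\pm u$. The vectors $Z_{li}(\cdot)$ with
$l>k\geq i$ remain independent and still satisfy \eqref{eq:moments}. Thus the two
factors in \eqref{eq:rows} are conditionally independent. The sum inside each
factor is centered and has exactly the covariance of $(B(y_a))_{a\leq b}$. Moreover,
\[
 \sum_{i\leq k}|u_i|^\gamma\,\E[|Z_{li}(y_a)|^\gamma\mid\cU]
 \leq C_M\|u\|_\infty^{\gamma-2}\leq C_Mk^{-2/27}.
\]
By Lyapunov's central limit theorem, the conditional mean of each factor is
bounded by a quantity that tends to zero as $k\to\infty$, uniformly in $j$, in the
conditioning, and in the subsequence. Hence \eqref{eq:rows} tends to zero with the
same uniformity. Together with \eqref{eq:cutoff} and \eqref{eq:replace}, this
proves \eqref{eq:wavegoal}.
\end{proof}

\end{document}
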